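\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{Theorem}{Theorem}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Example}[Theorem]{Example}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\Qbar}{\overline{\mathbf{Q}}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\rR}{\mathrm{R}}
\newcommand{\rL}{\mathrm{L}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title[Extending vector bundles from surfaces]{Extending vector bundles from surfaces is undecidable}
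\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
\noindent We construct a smooth surface $Y$ in a smooth projective threefold $X$ such that, in each rank $r\geq 2$, no algorithm decides whether a vector bundle on $Y$ extends to $X$. By contrast, we show that a vector bundle on a surface in a smooth projective variety is a direct summand of an extendable bundle if and only if it extends to first order.
\end{abstract}

\maketitle

\section{Introduction}

When is a vector bundle $V$ on a subvariety $Y\subset X$ the restriction of a vector bundle on $X$? For ample divisors the classical tool is the Grothendieck--Lefschetz theory \cite{SGA2}, which passes through the formal completion along $Y$. The obstructions to extending over the infinitesimal neighborhoods of $Y$ go back to Griffiths \cite{Griffiths} (see also \cite{BC}). For curves there is a complete answer in large rank: Mathur \cite{Mathur} proved that if $X$ is projective, $\dim Y=1$ and $\mathrm{rank}(V)\geq\dim X$, then $V$ extends as soon as its determinant does. One might hope for a similar theorem about surfaces, with a longer list of obstructions. We show that there is no computable criterion at all, whatever the rank. This is so even when $X$ is a threefold and the infinitesimal, topological and $K$-theoretic obstructions all vanish.

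Recall that a set of integers is \emph{recursively enumerable} if some computer program prints exactly its elements.

\begin{Theorem}[Main Theorem]\label{main}
Let $k$ be an algebraically closed field of characteristic zero and let $S\subset\bZ$ be recursively enumerable. There are a smooth projective threefold $(X,\cO_X(1))$, a smooth connected surface $Y\subset X$ and a rank two vector bundle on $Y\times\bA^1$, all defined over $\Qbar$, whose fibers $V_a$ $(a\in k)$ have the following properties.
\begin{enumerate}
\item The bundles $V_a$ are $\mu$-stable and pairwise non-isomorphic. All are extensions of the same two line bundles, and these line bundles extend to $X$.
\item Every $V_a$ extends to an \'etale neighborhood of $Y$, and hence to the formal completion of $X$ along $Y$.
\item For $a\in k$, the following are equivalent:
\begin{enumerate}
\item $a\in S$;
\item $V_a$ extends to $X$;
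\item for some, possibly empty, list of integers $m_1,\dots,m_l$, the bundle $V_a\oplus\bigoplus_i\cO_Y(m_i)$ extends to a Zariski neighborhood of $Y$.
\end{enumerate}
\end{enumerate}
\end{Theorem}

\noindent Some recursively enumerable sets have an undecidable membership problem, so we obtain:

\begin{Corollary}\label{undecidable}
For all integers $n>s\geq 2$ there is a pair $Y\subset X$ of smooth projective varieties over $\Qbar$, of dimensions $s$ and $n$, with the following property. For each $r\geq 2$, no algorithm decides whether a given rank $r$ vector bundle on $Y$, whose determinant extends to $X$, itself extends to $X$.
\end{Corollary}

By (3c), it does not help to ask only for a stable extension in the sense of Horrocks \cite{Horrocks}, where one may add twists of $\cO_Y$. The situation changes completely if an arbitrary summand is allowed. Then a single cohomology class settles the matter.

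\begin{Theorem}\label{summand}
Let $X$ be a smooth projective variety over an algebraically closed field of any characteristic. Let $Y\subset X$ be a closed subscheme which has dimension at most two or is a Cartier divisor. A vector bundle on $Y$ is a direct summand of a bundle that extends to $X$ if and only if it extends to the first infinitesimal neighborhood of $Y$.
\end{Theorem}

\noindent Three ideas go into the proof of Theorem \ref{main}.
\begin{enumerate}
\item The surface $Y$ is a fiber of a map from $X$ to an elliptic curve $T$ with $\mathrm{End}(T)=\bZ$. Any extension of $V_a$ determines a homomorphism from $T$ to $\Pic^0(Y)=T^{N+1}$, that is, a vector of integers.
\item Mukai's Fourier transform \cite{Mukai} lets us prescribe the way the cohomology of a line bundle varies over $\Pic^0(Y)$. We use it to impose a polynomial equation on those integers.
\item Every recursively enumerable set is Diophantine, by the theorem of Davis, Putnam, Robinson and Matiyasevich \cite{Mat}.
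\end{enumerate}

\begin{Example}
Take $S=\emptyset$ and $k=\mathbf{C}$. We get a line of stable bundles on $Y$, none of which extends to a Zariski neighborhood of $Y$. In particular, none is the restriction of a perfect complex on $X$, since such a complex would be a vector bundle near $Y$. Yet by (1) each $V_a$ extends topologically and its class in $K_0(Y)$ comes from $X$. By (2) it extends holomorphically near $Y$, and by Theorem \ref{summand} it is a direct summand of a bundle which extends to $X$. For other choices of $S$, the members of the family that extend can be those indexed by the primes, or by the Turing machines that halt.
\end{Example}

The device of reading integers off the differentials of endomorphisms of an elliptic curve is due to Denef \cite{Denef}. Moret-Bailly \cite{MB} used it to prove that Hilbert's tenth problem is undecidable over semilocal rings of function fields in characteristic zero. In topology, the extension problem for continuous maps was shown to be undecidable in \cite{CKMVW}, and \cite{Poonen} surveys other undecidable problems. We know of no earlier result of this kind on extending algebraic vector bundles. Theorem \ref{summand} is a global version of a theorem of Auslander, Ding and S{\o}lberg on weakly liftable modules over a hypersurface \cite{ADS} (see also \cite{Dao}). Its proof combines the approximations of Auslander and Buchweitz \cite{AB} with the derived description of the first obstruction used by Arinkin and C\u{a}ld\u{a}raru \cite{AC}.

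Our method for Theorem \ref{main} needs characteristic zero, and the surface it produces has trivial normal bundle. We prove no undecidability result for ample divisors, or for bundles of rank less than $\dim X$ on curves.

\section{Some Lemmas}

\begin{center}\emph{Outside of Lemma \ref{approx} and Section \ref{last}, the field $k$ is algebraically closed\\ of characteristic zero.}\end{center}

Let $A$ and $B$ be dual abelian varieties of dimension $g$, and let $\cP$ be the normalized Poincar\'e bundle on $A\times B$. For a morphism $\gamma:U\to B$ we write $\cP_\gamma$ for the pullback of $\cP$ to $A\times U$, and also for its pullback to any scheme over $A\times U$. Put $\Lambda=\cO_{B,0}$. Our first lemma realizes any system of linear equations over $\Lambda$ as a space of sections on $A$.

\begin{lemma}\label{fourier}
Let $M$ be a nonzero finitely generated $\Lambda$-module. There is a nonzero vector bundle $W$ on $A$ with the following property. For every Noetherian $\Lambda$-algebra $R$, with associated morphism $\gamma:\Spec R\to B$, there is an isomorphism
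\[\rH^0(A_R,W\otimes\cP_\gamma)\cong\Hom_\Lambda(M,R),\]
and these isomorphisms are functorial in $R$.
\end{lemma}

\begin{proof}
Choose a coherent sheaf $\cG$ on $B$ with stalk $M$ at the origin. Twisting $\cG$ by a high power of an ample line bundle, we may assume that $\rR^ip_{A*}(p_B^*\cG\otimes\cP)=0$ for all $i>0$. The sheaf $p_B^*\cG\otimes\cP$ is flat over $A$, so its direct image is a vector bundle. Let $W$ be the dual bundle. Grothendieck duality for $p_A$ gives
\[W\cong\rR p_{A*}(p_B^*\cG^\vee\otimes\cP^{-1})[g],\qquad\text{where }\cG^\vee=\rR\underline{\Hom}(\cG,\cO_B).\]
Mukai's theorem \cite[Theorem 2.2]{Mukai} says that $\rR p_{B*}(p_A^*(-)\otimes\cP)$ is an equivalence of derived categories, with quasi-inverse $\rR p_{A*}(p_B^*(-)\otimes\cP^{-1})[g]$. Therefore
\[\rR p_{B*}(p_A^*W\otimes\cP)\cong\cG^\vee.\]
Since $\Lambda$ is regular, $M$ has a finite free resolution. Derived base change now gives
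\[\rR\Gamma(A_R,W\otimes\cP_\gamma)\cong\rR\!\Hom_\Lambda(M,\Lambda)\otimes^{\rL}_\Lambda R\cong\rR\!\Hom_\Lambda(M,R),\]
functorially in $R$, and we take $\rH^0$. The bundle $W$ is nonzero because $\Hom_\Lambda(M,k)\neq0$.
\end{proof}

Lemma \ref{fourier} will give us a family of high-dimensional varieties over a curve. The next lemma cuts it down to a family of surfaces. From now on $T$ is a smooth connected projective curve with a point $0$, and subscripts denote base change over $T$.

\begin{lemma}\label{lefschetz}
Let $Z\to A\times T$ be a composition of projective bundles, and suppose that the fibers of $Z\to T$ have dimension $m\geq3$. Let $H$ be a very ample line bundle on $Z$ and $G$ a vector bundle on $Z_0$. For $d\gg0$, let $X$ be the intersection of $m-2$ general members of $|H^{\otimes d}|$ and put $Y=X_0$. Then:
\begin{enumerate}
\item $X$ is a smooth connected threefold, flat over $T$, and $Y$ is a smooth connected surface;
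\item $\rH^i(Z_0,I_Y\otimes G)=0$ for $i\leq2$, where $I_Y$ is the ideal of $Y$ in $Z_0$;
\item if $U\subset T$ is an open neighborhood of $0$ and $\cL$ is a line bundle on $X_U$ which is trivial on $Y$, then after shrinking $U$ we have $\cL\cong\cP_\gamma$ for a morphism $\gamma:U\to B$ with $\gamma(0)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Bertini's theorem on $Z$ and on $Z_0$, all the partial intersections are smooth, connected and transverse to $Z_0$. This gives (1), since an integral scheme which dominates $T$ is flat over $T$.

For (2), use the Koszul resolution of $I_Y$. It suffices to have
\[\rH^{i+j-1}(Z_0,G\otimes H^{\otimes -jd})=0\qquad\text{for }i\leq2\text{ and }1\leq j\leq m-2.\]
Here $i+j-1<m$, so this holds for $d\gg0$ by Serre duality and Serre vanishing.

For (3), shrink $U$ until all the partial intersections are smooth over $U$. For each geometric point $u$ of $U$, the maps
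\[B=\Pic^0(A)\to\Pic^0(Z_u)\to\Pic^0(X_u)\]
are isomorphisms. For the first this holds because $Z_u$ is a tower of projective bundles over $A$. For the second it is the Lefschetz hyperplane theorem, as $\dim X_u=2$. The relative Picard scheme $\Pic_{X_U/U}$ exists \cite[Theorem 9.4.8]{Kleiman}, and $\cP$ defines a morphism $B\times U\to\Pic_{X_U/U}$ which is an open immersion on each fiber. Its source is flat over $U$, so it is an open immersion \cite[17.9.5]{EGA}. The section of $\Pic_{X_U/U}$ defined by $\cL$ passes through $(0,0)\in B\times U$. Near $0$ it is therefore the graph of a morphism $\gamma$ with $\gamma(0)=0$. Then $\cL$ and $\cP_\gamma$ differ by a line bundle pulled back from $U$ \cite[Theorem 9.2.5]{Kleiman}, and this becomes trivial when we shrink $U$ again.
\end{proof}

We will have to control \emph{all} extensions of a given bundle, so we need to know that they inherit its filtration. It is essential that this happens on a Zariski neighborhood, and not only on an \'etale one. We write $\mu_{\max}$ and $\mu_{\min}$ for the largest and smallest Harder--Narasimhan slopes.

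\begin{lemma}\label{lifting}
Let $Y\subset X$ be as in Lemma \ref{lefschetz}, let $U\subset T$ be an open neighborhood of $0$, and let $\cE$ be a vector bundle on $X_U$. Suppose that
\[0\to F\to\cE|_Y\to G\to0\]
is an exact sequence of vector bundles with $\Ext^1_Y(F,G)=0$, and that $\mu_{\min}(F)>\mu_{\max}(G)$ for some polarization of $X$. Then, after shrinking $U$, this sequence is the restriction of an exact sequence of vector bundles $0\to\mathcal{F}\to\cE\to\cG\to0$ on $X_U$.
\end{lemma}

\begin{proof}
Let $\mathcal{Q}\to U$ be the relative Quot scheme of quotients of $\cE$ with the Hilbert polynomial of $G$. We claim that the given quotient is the only point of $\mathcal{Q}$ over $0$. Let $F'\subset\cE|_Y$ have the same Hilbert polynomial as $F$. Let $J$ be its image in $G$, and let $j$ be the rank of $J$. Then $F/(F\cap F')$ also has rank $j$. If $j>0$, it follows that
\[\deg F'=\deg(F\cap F')+\deg J\leq\deg F-j\mu_{\min}(F)+j\mu_{\max}(G)<\deg F,\]
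which is absurd. So $j=0$, and $J=0$ because $G$ is torsion-free. Thus $F'\subset F$, and the two are equal since they have the same Hilbert polynomial.

The obstructions to lifting this point along a small extension lie in $\Ext^1(F,G)=0$. The lifts form a torsor under $\Hom(F,G)$, which vanishes by the slope inequality (see \cite[\S2.2]{HL}). Hence $\mathcal{Q}\to U$ is \'etale at its unique point over $0$. It is also proper, so it is finite \'etale of degree one over a smaller $U$, and thus an isomorphism there. The universal quotient is flat over $U$ and locally free on $Y$. It is therefore locally free after one more shrinking.
\end{proof}

The last lemma is needed only for Theorem \ref{summand}, and its proof follows \cite{AB}. Let $i:Y\to X$ be a closed subscheme of a smooth projective variety over an algebraically closed field of any characteristic, and fix a vector bundle $V$ on $Y$. Call a coherent sheaf $K$ on $X$ \emph{positive} if
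\[\Hom_{D(Y)}(V,\rL i^*K[j])=0\qquad\text{for all }j>0.\]

\begin{lemma}\label{approx}
For every coherent sheaf $F$ on $X$ there are exact sequences
\[0\to K\to E\to F\to0\qquad\text{and}\qquad0\to F\to K_1\to E_1\to0\]
in which $E$ and $E_1$ are locally free, and $K$ and $K_1$ are positive.
\end{lemma}

\begin{proof}
By Serre vanishing, $\cO_X(l)$ is positive for $l\gg0$. By the long exact sequence, the quotient of a positive sheaf by a positive subsheaf is positive.

The first sequence for $F$ produces the second. Indeed, for $l\gg0$ we may embed $E$ in a sum $P$ of copies of $\cO_X(l)$ with locally free quotient $E_1$, and then we set $K_1=P/K$.

We construct the first sequence by induction on the largest projective dimension of a stalk of $F$, which is finite because $X$ is smooth. If $F$ is locally free, take $K=0$. Otherwise choose $0\to F'\to E_0\to F\to0$ with $E_0$ locally free. By induction there is a sequence $0\to F'\to K'\to E'\to0$ with $K'$ positive and $E'$ locally free. The pushout $E=(E_0\oplus K')/F'$ is an extension of $E'$ by $E_0$, so it is locally free. It is also an extension of $F$ by $K'$.
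\end{proof}

\section{Proof of the main theorem}

\begin{proof}[\textbf{Proof of Theorem \ref{main}}]
All the choices in the construction are made over $\Qbar$ and then pulled back to $k$. This base change does not affect the properties we use.

\medskip\noindent\emph{Step 1: the equations.} By \cite{Mat} there is a polynomial $q\in\bZ[x_1,\dots,x_N]$ such that
\[S=\{a\in\bZ\mid q(a,n_2,\dots,n_N)=0\text{ for some }n_2,\dots,n_N\in\bZ\}.\]
We may assume that $N\geq2$. Multiplying $q$ by $2x_2+1$ does not change its integer zeros, so we may also assume that
\begin{equation}\label{halfroot}
q(a,-\tfrac12,0,\dots,0)=0\qquad\text{for all }a\in k.
\end{equation}
Fix $e\geq\max(1,\deg q)$ and let $Q(x_0,\dots,x_N)=x_0^e\,q(x_1/x_0,\dots,x_N/x_0)$.

Let $(T,0)$ be an elliptic curve with $\mathrm{End}(T)=\bZ$, and let $t$ be a local parameter at $0$. Put $B=T^{N+1}$, let $A$ be its dual, and let $z_0,\dots,z_N\in\Lambda=\cO_{B,0}$ be the pullbacks of $t$ under the projections. For $\mathbf{n}=(n_0,\dots,n_N)\in\bZ^{N+1}$ define
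\[\gamma_{\mathbf{n}}:T\to B,\qquad x\mapsto(n_0x,\dots,n_Nx).\]
Then $\gamma_{\mathbf{n}}^*z_i\equiv n_it \pmod{t^2}$. A morphism from an open neighborhood of $0\in T$ to $B$ which sends $0$ to $0$ extends to a homomorphism $T\to B$. It is therefore one of the $\gamma_{\mathbf{n}}$. We write $\delta=\gamma_{(1,0,\dots,0)}$.

Apply Lemma \ref{fourier} to the modules
\[M_1=\Lambda/(z_0),\qquad M_2=\frac{\Lambda f_0\oplus\Lambda f_1\oplus\Lambda f_2}{\big(z_1f_0-z_0f_1,\ \ Q(z)f_0-z_0^ef_2\big)}\]
to get vector bundles $W_1$ and $W_2$ on $A$. On $A\times T$ set
\[\cW=(W_1\otimes\cP_\delta^{-1})\oplus W_2,\qquad\text{and let}\qquad Z=\bP(\cW)\times\bP^1.\]
Here $\bP(\cW)$ is the bundle of quotient lines, so its tautological bundle $\zeta$ has direct image $\cW$. The fibers of $Z\to T$ have dimension $m\geq3$. Let $\eta=\cO_{\bP^1}(1)$ and define
\[L=\zeta\otimes\eta^{-2}.\]

Let $(T',0')\to(T,0)$ be an \'etale neighborhood, and put $R=\cO_{T',0'}$. Let $\gamma:\Spec R\to B$ be a morphism sending the closed point to $0$. The bundle $\eta^{-2}$ has no sections and a one-dimensional $\rH^1$. Hence
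\[\rH^1(Z_R,L\otimes\cP_\gamma)=\rH^0(A_R,W_1\otimes\cP_{\gamma-\delta})\oplus\rH^0(A_R,W_2\otimes\cP_\gamma),\]
where we scale the isomorphism $\cP_\gamma\otimes\cP_\delta^{-1}\cong\cP_{\gamma-\delta}$ so that it respects the trivializations over the closed point. By Lemma \ref{fourier}, this is the module of all $(w,u_0,u_1,u_2)\in R^4$ such that
\begin{equation}\label{system}
\big((\gamma-\delta)^*z_0\big)\,w=0,\qquad(\gamma^*z_1)\,u_0=(\gamma^*z_0)\,u_1,\qquad Q(\gamma^*z)\,u_0=(\gamma^*z_0)^e\,u_2.
\end{equation}
The same computation over the residue field gives $\rH^1(Z_0,L)=k^4$, since all the coefficients in \eqref{system} vanish at the closed point. By functoriality, restriction to $Z_0$ is evaluation at $0'$. For $a\in k$ define
\[\xi_a=(1,1,a,0)\in\rH^1(Z_0,L).\]

Suppose that $\xi_a$ lifts to $\rH^1(Z_R,L\otimes\cP_\gamma)$. Then $w$ is a unit, so the first equation forces the first component of $\gamma$ to be the structure map to $T$. Assume that this is the case, so that $\gamma^*z_0=t$, and write $\gamma^*z_i\equiv\nu_it\pmod{t^2}$ with $\nu_i\in k$. The other two equations then have a unique solution for each $u_0\in R$, namely
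\[u_1=u_0\cdot\gamma^*z_1/t,\qquad u_2=u_0\cdot Q(\gamma^*z)/t^e.\]
If $u_0(0')=1$, these take the values $\nu_1$ and $q(\nu_1,\dots,\nu_N)$ at $0'$. We conclude:
\begin{equation}\label{criterion}
\begin{gathered}
\xi_a\text{ lifts to }\rH^1(Z_R,L\otimes\cP_\gamma)\text{ if and only if the first component of }\gamma\\
\text{is the structure map, }\nu_1=a\text{ and }q(\nu_1,\dots,\nu_N)=0.
\end{gathered}
\end{equation}

\medskip\noindent\emph{Step 2: the threefold and the bundles.} Let $h$ be a very ample class on $\bP(\cW)$. On the fiber $\bP(\cW)_0$, which has dimension $m-1$, put
\[\alpha=\zeta\cdot h^{m-2},\qquad\beta=h^{m-1}.\]
There $\zeta$ is nontrivial and has a nonzero section, so $\alpha>0$. Replacing $h$ by a large multiple, we may assume that $2\beta>(m-2)\alpha$.

Apply Lemma \ref{lefschetz} with $H=h+\eta$ and $G=L\oplus L^{-1}$ to obtain $Y\subset X\subset Z$. The bundle $L^{-1}$ has no cohomology on $Z_0$, because it has degree $-1$ on the positive-dimensional fibers of $\bP(\cW)\to A\times T$. So Lemma \ref{lefschetz}(2) gives
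\begin{equation}\label{vanishing}
\rH^1(Y,L^{-1})=0,\qquad\rH^1(Z_0,L)\cong\rH^1(Y,L),\qquad\rH^2(Z_0,I_Y\otimes L)=0.
\end{equation}

For rational $c>0$, let $\deg_c$ be the degree on $Y$ with respect to the ample class $h+c\eta$. Since $H^{m-2}=h^{m-2}+(m-2)h^{m-3}\eta$, we have
\[\deg_cL=d^{m-2}\big((m-2)\alpha-2\beta+c\alpha\big).\]
This changes sign, from negative to positive, at some $c_0>0$. Fix a rational $c_+>c_0$. Also fix a rational $c_-$ with $0<c_-<c_0$, so close to $c_0$ that
\begin{equation}\label{wall}
0<-\deg_{c_-}L<2\min(1,c_-).
\end{equation}

Choose an ample line bundle $L_2$ on $X$ such that $L_1=L\otimes L_2$ is ample as well. Let $\cO_X(1)$ be a very ample multiple of $h+c_-\eta$ such that $\cO_X(1)\otimes L_i^{-1}$ is ample for $i=1,2$. Finally, define $V_a$ as the extension
\begin{equation}\label{defV}
0\to L_1|_Y\to V_a\to L_2|_Y\to0
\end{equation}
with class $\xi_a|_Y$. This class is an affine-linear function of $a$, so the $V_a$ are the fibers of a vector bundle on $Y\times\bA^1$.

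\medskip\noindent\emph{Step 3: proof of (1).} The sequence \eqref{defV} does not split, because $\xi_a|_Y\neq0$ by \eqref{vanishing}. Let $F\subset V_a\otimes L_2^{-1}$ be an invertible subsheaf. We must show that $\deg_{c_-}F<\frac12\deg_{c_-}L$. If $F$ maps to zero in $\cO_Y$, then $F\subset L|_Y$, and the inequality holds because $\deg_{c_-}L<0$. Otherwise $F\cong\cO_Y(-D)$ for an effective divisor $D$, and $D\neq0$ because the sequence does not split. The classes $h$ and $\eta$ are nef and their sum is ample, so
\[\deg_{c_-}D\geq\min(1,c_-)\deg_1D\geq\min(1,c_-).\]
The inequality now follows from \eqref{wall}. Thus $V_a$ is $\mu$-stable for $\cO_X(1)$.

Since $\deg_{c_+}L>0$, there is no nonzero map $L_1|_Y\to L_2|_Y$. An isomorphism $V_a\cong V_b$ therefore respects the sequences \eqref{defV}. So $\xi_a$ and $\xi_b$ are proportional, and $a=b$.

\medskip\noindent\emph{Step 4: proof of (2).} Let $a\in k$ and put $(\nu_1,\dots,\nu_N)=(a,-\frac12,0,\dots,0)$. The map $(z_1,\dots,z_N)$ from a neighborhood of $0\in T^N$ to $\bA^N$ is \'etale at $0$. Pull it back along $(\nu_1t,\dots,\nu_Nt)$. We obtain an \'etale neighborhood $(T',0')$ of $(T,0)$ and a morphism $\gamma:T'\to B$ with $\gamma(0')=0$, whose first component is the structure map and which satisfies $\gamma^*z_i=\nu_it$ for $i\geq1$. By \eqref{halfroot} and \eqref{criterion}, the class $\xi_a$ lifts to $\rH^1(Z_{T'},L\otimes\cP_\gamma)$ once we shrink $T'$. We may also assume that $0'$ is the only point over $0$. Restrict the corresponding extension to $X_{T'}$ and twist it by $L_2$. This extends $V_a$ to the \'etale neighborhood $X_{T'}$ of $Y$.

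\medskip\noindent\emph{Step 5: (a) implies (b).} From now on $R=\cO_{T,0}$. Suppose that $a\in S$, and choose integers with $q(a,n_2,\dots,n_N)=0$. Let $\gamma=\gamma_{\mathbf{n}}$ for $\mathbf{n}=(1,a,n_2,\dots,n_N)$. By \eqref{criterion}, the class $\xi_a$ lifts to
\[\rH^1(Z_R,L\otimes\cP_\gamma)=\varinjlim_D\ \rH^1\big(Z,L\otimes\cP_\gamma\otimes\cO_T(D)\big),\]
where $D$ runs over the effective divisors on $T$ which do not contain $0$. For a suitable $D$ we get an extension of vector bundles on all of $Z$,
\[0\to L\otimes\cP_\gamma\otimes\cO_T(D)\to\cE\to\cO_Z\to0,\]
whose class restricts to $\xi_a$ on $Z_0$. Then $\cE|_X\otimes L_2$ extends $V_a$.

It is clear that (b) implies (c).

\medskip\noindent\emph{Step 6: (c) implies (a).} Since $X\to T$ is proper, every Zariski neighborhood of $Y$ contains $X_U$ for some open neighborhood $U$ of $0$. So we are given a vector bundle $\cE$ on $X_U$ with
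\[\cE|_Y\cong P_+\oplus V_a\oplus P_-.\]
Here $P_+$ is a sum of bundles $\cO_Y(l)$ with $l\geq1$, and $P_-$ is a sum of bundles $\cO_Y(l)$ with $l\leq0$. We shrink $U$ as needed, and we compute slopes with $\deg_{c_+}$. Then
\[\deg_{c_+}\cO_Y(1)>\deg_{c_+}L_1>\deg_{c_+}L_2>0.\]
Moreover, the ampleness conditions of Step 2 and Kodaira vanishing on $Y$ give
\[\Ext^1(P_+,V_a\oplus P_-)=0,\qquad\Ext^1(V_a,P_-)=0.\]
If $P_+\neq0$, Lemma \ref{lifting} lets us pass to a quotient bundle of $\cE$ which restricts to $V_a\oplus P_-$. If $P_-\neq0$, it then lets us pass to a subbundle which restricts to $V_a$. So we may assume that $\cE|_Y\cong V_a$.

By \eqref{vanishing}, Lemma \ref{lifting} applies a third time, to the sequence \eqref{defV}. It gives an exact sequence
\[0\to\cL_1\to\cE\to\cL_2\to0\]
on $X_U$, with $\cL_1$ and $\cL_2$ invertible, which restricts to \eqref{defV}. The line bundle $\cL_1\otimes\cL_2^{-1}\otimes L^{-1}$ is trivial on $Y$. By Lemma \ref{lefschetz}(3) and Step 1, it is isomorphic to $\cP_\gamma$ with $\gamma=\gamma_{\mathbf{n}}$ for some $\mathbf{n}\in\bZ^{N+1}$. Our sequence thus defines a class
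\[\xi\in\rH^1(X_R,L\otimes\cP_\gamma)\]
which restricts to a nonzero multiple of $\xi_a|_Y$. After scaling $\xi$, we may assume that it restricts to $\xi_a|_Y$.

The ideal $I_X\subset\cO_Z$ is flat over $T$ and restricts to $I_Y$ on $Z_0$. By the last assertion of \eqref{vanishing} and the theorem on cohomology and base change,
\[\rH^2(Z_R,I_X\otimes L\otimes\cP_\gamma)=0.\]
Hence $\xi$ lifts to $\rH^1(Z_R,L\otimes\cP_\gamma)$. The restriction of this lift to $Z_0$ is $\xi_a$, by the middle assertion of \eqref{vanishing}. Now \eqref{criterion} shows that $n_1=a$ and $q(n_1,\dots,n_N)=0$. Therefore $a\in S$.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{undecidable}}]
Apply Theorem \ref{main} to a recursively enumerable set $S$ whose membership problem is undecidable. For a fixed affine cover of $Y$, the transition matrices of $V_a$ are fixed polynomials in $a$ defined over a number field. So the bundle $V_a\oplus\cO_Y^{\oplus r-2}$ can be computed from the integer $a$. Its determinant extends to $X$, and by (3) the bundle itself extends if and only if $a\in S$. This settles the case $(s,n)=(2,3)$.

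In general, pull these bundles back to
\[Y\times\bP^{s-2}\times\{\mathrm{pt}\}\subset X\times\bP^{s-2}\times\bP^{n-s-1}.\]
An extension of the original bundle pulls back to an extension of the new one. Conversely, an extension of the new bundle restricts on $X\times\{\mathrm{pt}\}\times\{\mathrm{pt}\}$ to an extension of the original one.
\end{proof}

\section{Proof of the theorem on direct summands}\label{last}

\begin{proof}[\textbf{Proof of Theorem \ref{summand}}]
Let $i:Y\to X$ be the inclusion and $I$ the ideal of $Y$. Let $j:Y_1\to X$ be the subscheme defined by $I^2$, and let $V$ be a vector bundle on $Y$.

The obstruction to extending $V$ to $Y_1$ is a class in $\rH^2(Y,\underline{\mathrm{End}}(V)\otimes I/I^2)$. It is obtained by lifting transition matrices and measuring the failure of the cocycle condition. Using block diagonal lifts, one sees that the obstruction for $V\oplus V'$ has the obstruction for $V$ as a component. So if $V\oplus V'$ extends to $X$, then $V$ extends to $Y_1$.

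Conversely, suppose that $V_1$ is a vector bundle on $Y_1$ which extends $V$. Put
\[C=\rL i^*i_*V,\qquad C_1=\rL i^*j_*V_1.\]
These are bounded complexes in degrees $\leq0$, and both have $\cH^0=V$. We first show that the natural map $C\to V$ has a section in $D(Y)$.

The surjection $j_*V_1\to i_*V$ induces a map $C_1\to C$ which is the identity on $\cH^0$. On $\cH^{-1}$ it is locally a sum of copies of
\[\Tor_1^{\cO_X}(\cO_X/I^2,\cO_X/I)=I^2/I^3\longrightarrow I/I^2=\Tor_1^{\cO_X}(\cO_X/I,\cO_X/I),\]
which is zero. Consider the triangle
\[\cH^{-1}(C)[1]\to\tau_{\geq-1}C\to V\to\cH^{-1}(C)[2].\]
By naturality, its last arrow factors through the zero map $\cH^{-1}(C_1)[2]\to\cH^{-1}(C)[2]$. Hence $\tau_{\geq-1}C\to V$ has a section. The obstruction to lifting this section to $C$ lies in $\Hom(V,\tau_{\leq-2}C[1])$. This group vanishes provided that
\[\rH^{l+1}(Y,V^\vee\otimes\cH^{-l}(C))=0\qquad\text{for all }l\geq2.\]
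That holds if $\dim Y\leq2$. It also holds if $Y$ is a Cartier divisor, because then $\cH^{-l}(C)=0$ for $l\geq2$. So we have a section $\sigma:V\to C$.

By Lemma \ref{approx} there is an exact sequence $0\to K\to E\to i_*V\to0$ on $X$, with $E$ locally free and $K$ positive. It restricts to a triangle
\[\rL i^*K\to E|_Y\to C\to\rL i^*K[1].\]
Since $\Hom(V,\rL i^*K[1])=0$, the section $\sigma$ lifts to a map $V\to E|_Y$. The composite $V\to E|_Y\to C\to V$ is the identity, so $V$ is a direct summand of $E|_Y$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AC}
D.~Arinkin and A.~C\u{a}ld\u{a}raru.
\newblock When is the self-intersection of a subvariety a fibration?
\newblock {\em Adv. Math.}, 231:815--842, 2012.

\bibitem{AB}
M.~Auslander and R.-O.~Buchweitz.
\newblock The homological theory of maximal Cohen--Macaulay approximations.
\newblock {\em M\'em. Soc. Math. France}, 38:5--37, 1989.

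\bibitem{ADS}
M.~Auslander, S.~Ding and {\O}.~S{\o}lberg.
\newblock Liftings and weak liftings of modules.
\newblock {\em J. Algebra}, 156:273--317, 1993.

\bibitem{BC}
V.~Baranovsky and H.~Chang.
\newblock Obstructions to extension of vector bundles.
\newblock arXiv:2210.00195, 2022.

\bibitem{CKMVW}
M.~\v{C}adek, M.~Kr\v{c}\'al, J.~Matou\v{s}ek, L.~Vok\v{r}\'inek and U.~Wagner.
\newblock Extendability of continuous maps is undecidable.
\newblock {\em Discrete Comput. Geom.}, 51:24--66, 2014.

\bibitem{Dao}
H.~Dao.
\newblock On liftable and weakly liftable modules.
\newblock arXiv:math/0701884, 2007.

\bibitem{Denef}
J.~Denef.
\newblock The Diophantine problem for polynomial rings and fields of rational functions.
\newblock {\em Trans. Amer. Math. Soc.}, 242:391--399, 1978.

\bibitem{Griffiths}
P.~A. Griffiths.
\newblock The extension problem in complex analysis II: embeddings with positive normal bundle.
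\newblock {\em Amer. J. Math.}, 88:366--446, 1966.

\bibitem{EGA}
A.~Grothendieck.
\newblock \'El\'ements de g\'eom\'etrie alg\'ebrique IV, quatri\`eme partie.
\newblock {\em Inst. Hautes \'Etudes Sci. Publ. Math.}, 32, 1967.

\bibitem{SGA2}
A.~Grothendieck.
\newblock {\em Cohomologie locale des faisceaux coh\'erents et th\'eor\`emes de Lefschetz locaux et globaux (SGA 2)}.
\newblock North-Holland, 1968.

\bibitem{Horrocks}
G.~Horrocks.
\newblock On extending vector bundles over projective space.
\newblock {\em Quart. J. Math. Oxford}, 17:14--18, 1966.

\bibitem{HL}
D.~Huybrechts and M.~Lehn.
\newblock {\em The geometry of moduli spaces of sheaves}.
\newblock Cambridge University Press, second edition, 2010.

\bibitem{Kleiman}
S.~L. Kleiman.
\newblock The Picard scheme.
\newblock In {\em Fundamental algebraic geometry}, Math. Surveys Monogr. 123, pages 235--321. Amer. Math. Soc., 2005.

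\bibitem{Mathur}
S.~Mathur.
\newblock Extending vector bundles on curves.
\newblock arXiv:2010.03221, 2020.

\bibitem{Mat}
Yu.~Matiyasevich.
\newblock Enumerable sets are Diophantine.
\newblock {\em Dokl. Akad. Nauk SSSR}, 191:279--282, 1970.

\bibitem{MB}
L.~Moret-Bailly.
\newblock Elliptic curves and Hilbert's tenth problem for algebraic function fields over real and $p$-adic fields.
\newblock {\em J. Reine Angew. Math.}, 587:77--143, 2005.

\bibitem{Mukai}
S.~Mukai.
\newblock Duality between $D(X)$ and $D(\hat X)$ with its application to Picard sheaves.
\newblock {\em Nagoya Math. J.}, 81:153--175, 1981.

\bibitem{Poonen}
B.~Poonen.
\newblock Undecidable problems: a sampler.
\newblock In {\em Interpreting G\"odel: critical essays}, pages 211--241. Cambridge University Press, 2014.

\end{thebibliography}

\end{document}
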